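\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Sums of squares of scalar functions: sharp regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Fefferman and Phong, a smooth nonnegative function on $\R^n$ is a finite sum of squares of $C^{1,1}$ functions. Korobenko and Sawyer reached $C^{2,\delta}$, for a small $\delta$ depending on $n$, under two differential inequalities, which hold for flat H\"older monotone functions. They showed that some hypothesis is needed for $n\ge5$, and left $n=2,3,4$ open.

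We prove that in the plane no hypothesis is needed: every smooth nonnegative function is a finite sum of squares of $C^{2,1/2}$ functions, and $\frac12$ is best possible. In all dimensions we remove one of the two differential inequalities and the loss in the exponent. As a consequence, a flat $\omega_s$-monotone function is a finite sum of squares of functions of any H\"older class of order less than $2/(1-s)$. This range is exact for every $n\ge3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fefferman and Phong \cite{FePh} found that a nonnegative $C^{3,1}$ function on $\R^n$ is a finite sum of squares of $C^{1,1}$ functions; see also Guan \cite{Gua} and Tataru \cite{Tat}. The applications to hypoellipticity described in \cite{KoSa} call for squares of \emph{regular} functions, meaning functions in $C^{2,\delta}$ for some $\delta>0$. Write $\C^\gamma=C^{k,\alpha}$ when $\gamma=k+\alpha$ and $0<\alpha\le1$.

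\begin{problem}\label{prob1}
For which $\gamma$ is every smooth nonnegative function on $\R^n$ locally a finite sum of squares of $\C^\gamma$ functions?
\end{problem}

For $n=1$ every $\gamma$ works, by Bony \cite{Bon}. For $n\ge4$ even $C^2$ fails, by Bony, Broglia, Colombini and Pernazza \cite{BBCP}. In the plane, the earlier results that we know of beyond $C^{1,1}$ all restrict the fourth derivatives. Bony \cite{Bon} obtains $C^2$ squares if $\nabla^4f$ vanishes wherever $f$ and $\nabla^2f$ do. Korobenko and Sawyer \cite[Theorem 4.7]{KoSa} and MacDonald \cite[Theorem 3]{Mac2} obtain H\"older versions when the even derivatives of order at least four are bounded by powers of $f$.

In general dimension, the main theorem of \cite{KoSa} assumes that $0<\delta,\eta<\frac12$, that $f\in C^{4,2\delta}$ is nonnegative, and that
\begin{equation}\label{KS}
|\nabla^4f|\le Cf^{\frac{\delta}{2+\delta}},\qquad \sup_{|\Theta|=1}[\partial_\Theta^2f]_+\le Cf^\eta .
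\end{equation}
It produces squares of $C^{2,\delta_{n-1}}$ functions, where $\delta_{n-1}\le\frac54(2\eta)^{n-1}\delta$. It is applied there to the following classes.

\begin{definition}[\cite{KoSa}]
A function $f\ge0$ is \emph{flat} if $f(x)=O(|x|^N)$ at the origin for all $N$, and \emph{elliptical} if $f(x)>0$ for $x\ne0$. Let $\omega$ be a concave increasing modulus of continuity with $\omega(1)=1$. Then $f$ is \emph{$\omega$-monotone} if $f(y)\le C\omega(f(x))$ whenever $|x|\le1$ and $y\in B_x=B(\frac x2,\frac{|x|}2)$. We put $\omega_s(t)=t^s$ for $0<s<1$.
\end{definition}

\begin{problem}\label{prob2}
What is the answer to Problem \ref{prob1} for elliptical flat smooth $\omega_s$-monotone functions?
\end{problem}

The exponent obtained in \cite{KoSa} is $2+O(s^{2n+2})$ for small $s$, and \cite[Remark 2.7]{KoSa} leaves open whether H\"older monotonicity is needed when $n=2,3,4$. We solve Problem \ref{prob1} in every dimension, and Problem \ref{prob2} for $n\ge3$. Monotonicity turns out to be needed for $n=3,4$ and superfluous for $n=2$.

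The planar case is the hard one. Where the fourth derivatives dominate, we reduce $f$ to a quartic in one variable and complete the square as in Ferrari's solution of the quartic. The task becomes that of threading a smooth function between two roots of the resolvent cubic. We do this by Chebyshev's alternation argument and a count of zeros, helped by a finiteness principle of Fefferman, Israel and Luli \cite{FIL}.

The theorems are stated in Section 2, and Section 3 collects facts about smooth nonnegative functions. Section 4 treats general dimension, Section 5 treats the plane, and Section 6 contains the counterexamples. The logical order is as follows.
\[
\begin{array}{ccccc}
\fbox{Lemma \ref{loc}}&\longrightarrow&\fbox{Theorem \ref{high}, Lemma \ref{mono}}&\longrightarrow&\fbox{Corollary \ref{cor}}\\[2pt]
\downarrow&&&&\uparrow\\[2pt]
\fbox{Lemmas \ref{prep}, \ref{one}}&\longrightarrow&\fbox{Theorem \ref{plane}}&&\fbox{Theorem \ref{counter}}\\[2pt]
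&&\uparrow&&\\[2pt]
\fbox{Lemmas \ref{roots}--\ref{def}}&\longrightarrow&\fbox{Theorem \ref{prov}, Lemma \ref{pass}}&&
\end{array}
\]

\section{Statements of main theorems on sums of squares}

Our H\"older norms include the suprema of the function and its derivatives, and $\partial_h=h\cdot\nabla$.

\begin{theorem}\label{plane}
There is an integer $N$ such that every nonnegative $f$ with $\|f\|_{C^N(\R^2)}\le1$ can be written
\[
f=\sum_{i=1}^Ng_i^2,\qquad \|g_i\|_{C^{2,1/2}(\R^2)}\le N .
\]
In particular, every smooth nonnegative function on $\R^2$ is a finite sum of squares of functions in $C^{2,1/2}_{\rm loc}(\R^2)$.
\end{theorem}

\begin{theorem}\label{high}
Let $n\ge1$, $\sigma>4$, and let $f\in\C^\sigma(\R^n)$ be nonnegative. If
\begin{equation}\label{G}
f(x+h)\le A\left(f(x)+|\partial_h^2f(x)|+|h|^\sigma\right),\qquad x,h\in\R^n,
\end{equation}
then $f$ is a finite sum of squares of functions in $\C^{\sigma/2}(\R^n)$. Condition \eqref{G} holds if
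\begin{equation}\label{even}
\partial_\Theta^jf\le Cf^{1-j/\sigma}\qquad\text{for all $|\Theta|=1$ and all even $j$ with } 4\le j<\sigma .
\end{equation}
\end{theorem}

Take $\sigma=4+2\delta$ with $0<\delta\le1$. Then the one-sided form of the first inequality in \eqref{KS} alone gives squares of $C^{2,\delta}$ functions, in every dimension. The theorem also extends the decomposition in \cite[Theorem 3]{Mac2} from $n=2$ to all $n$.

\begin{theorem}\label{counter}
In each case below, the decomposition fails on every neighbourhood of the origin.
\begin{enumerate}
\item There is an elliptical flat smooth function on $\R^2$ that is not a finite sum of squares of $C^{2,\beta}$ functions for any $\beta>\frac12$.
\item For $4<\sigma\le6$ there is a nonnegative $f\in\C^\sigma(\R^2)$ that is not a finite sum of squares of $\C^\gamma$ functions for any $\gamma>1+\frac\sigma4$.
\item Let $n\ge3$ and $\omega(t)/t\to\infty$ as $t\to0$. There is an elliptical flat smooth $\omega$-monotone function on $\R^n$ that is not a finite sum of squares of $\C^{2/(1-s)}$ functions for any $s\in(0,1)$ such that $\omega\ge\omega_s$ near $0$. If $\omega\ge\omega_s$ near $0$ for every $s$, it is not a finite sum of squares of regular functions.
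\end{enumerate}
\end{theorem}

Part (2) shows that a nonnegative $C^{4,\alpha}$ function on $\R^2$ need not be a sum of squares of $C^{2,\alpha/2}$ functions. This is the case listed as unknown in the introduction of \cite{Mac1}, where negative results are given for $n\ge3$.

\begin{corollary}\label{cor}
Let $0<s<1$. If $\gamma<\frac2{1-s}$, every elliptical flat smooth $\omega_s$-monotone function on $\R^n$ is a finite sum of squares of $\C^\gamma_{\rm loc}$ functions. For $n\ge3$ this is false when $\gamma\ge\frac2{1-s}$.
\end{corollary}

\begin{remark}
Two statements in the arXiv version of \cite{KoSa} need amending. First, Section 4.2 there says that the second inequality in \eqref{KS} cannot be dropped for $n\ge5$, but the supporting remark concerns only dropping both.

Second, Theorem 2.5(1) there conflicts with Corollary \ref{cor} when $s<\beta<\frac{2s}{1-s}$. Its example is $\varphi(t)L(W)+\psi(t)$ for $|W|\le t$. Here $L$ is a quartic form, $\varphi=e^{-1/t^2}$, and $\psi$ is $\varphi^{4/s'}$ up to a power of $t$, with $s<s'<\beta$. For small $c$ the ball $B_{(0,t)}$ contains the points $(W,(1-c)t)$ with $|W|=\sqrt c\,t/2$. At these the example reaches $\varphi(t)^{1/(1-c)^2}$, up to a power of $t$. So it is not $\omega_s$-monotone when $s>s'/4$.
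\end{remark}

\begin{remark}
We do not determine the least smoothness of $f$ needed in Theorem \ref{plane}. In particular we do not know whether the exponent $1+\frac\sigma4$ in Theorem \ref{counter}(2) can always be attained. Nor do we know the exact answer to Problem \ref{prob2} for $n=2$.
\end{remark}

\section{Smooth nonnegative functions}

We call a family \emph{uniformly SOS in $\C^\gamma$} on a set if, for some $N$, each member is there a sum of $N$ squares of functions of $\C^\gamma$ norm at most $N$. Constants may depend on the bounded family under discussion. We use freely that bounded subsets of $C^\infty$ are relatively compact.

\subsection{Localization}

This subsection follows \cite{FePh,Tat,Bon}. For functions $u_i$ bounded in $\C^{\sigma_i}$ on a ball $B$, put
\begin{equation}\label{rho}
\varrho(x)=\max_i\max_{0\le j<\sigma_i}|\nabla^ju_i(x)|^{1/(\sigma_i-j)} .
\end{equation}
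Taylor's formula gives $\varrho(x')\le C(\varrho(x)+|x-x'|)$. Hence $\varrho(x')\approx\varrho(x)$ when $|x-x'|\le c\varrho(x)$.

Let $B'$ be a smaller concentric ball and let $c$ be small. For any bounded function $\varrho$ that varies slowly in this sense, Whitney's construction gives points $x_\nu\in B'$, radii $r_\nu=\varrho(x_\nu)>0$, and smooth $\phi_\nu$ with
\begin{equation}\label{pu}
\operatorname{supp}\phi_\nu\subset B(x_\nu,cr_\nu),\qquad|\nabla^j\phi_\nu|\le C_jr_\nu^{-j},\qquad\sum\phi_\nu^2=1\ \text{ on }B'\cap\{\varrho>0\}.
\end{equation}
Each ball meets boundedly many others, so the balls split into boundedly many disjoint subfamilies. A sum of disjointly supported functions that are uniformly bounded in $\C^\gamma$ is bounded in $\C^\gamma$. Thus a sum of squares of such functions, boundedly many for each ball, can be \emph{regrouped} into a bounded number of squares.

\begin{lemma}\label{loc}
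Let $\mathcal F$ be a bounded family of nonnegative functions in $\C^\sigma(B)$. For $f\in\mathcal F$ define $\varrho$ by \eqref{rho}, and for $x\in B'$ with $r=\varrho(x)>0$ put $f_x(z)=r^{-\sigma}f(x+rz)$. On a fixed ball about $0$, the $f_x$ are bounded in $\C^\sigma$ and in every $C^k$, $k\ge\sigma$, in which $\mathcal F$ is bounded. Moreover $\max_{j<\sigma}|\nabla^jf_x(0)|=1$.

Suppose that every sequence of functions $f_x$ has a subsequence that is uniformly SOS in $\C^{\sigma/2}$ on some ball about $0$. Then $\mathcal F$ is uniformly SOS in $\C^{\sigma/2}$ on $B'$. The same holds for positive semidefinite matrix functions, with squares replaced by $vv^{\rm tr}$.
\end{lemma}

\begin{proof}
The bounds follow by scaling. By contradiction, there is an $N$ such that every $f_x$ is a sum of $N$ squares $g_{x,i}^2$ on $B(0,1/N)$, with norms at most $N$. Take $c<1/N$ in \eqref{pu}. The functions $\phi_\nu r_\nu^{\sigma/2}g_{x_\nu,i}((\cdot-x_\nu)/r_\nu)$ are bounded in $\C^{\sigma/2}$, and their squares add up to $f$ on $B'$. Now regroup.
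\end{proof}

\subsection{Preparation and functions of one variable}

We need the Malgrange preparation theorem with bounds.

\begin{lemma}\label{prep}
Let $f_\nu\to f_\infty$ in $C^\infty$ near the origin of $\R^{n-1}\times\R$, where $f_\nu\ge0$ and $f_\infty(0,y)$ vanishes to finite order $m$ at $y=0$. Then on a fixed neighbourhood and for large $\nu$,
\[
f_\nu=u_\nu\Pi_\nu,\qquad \Pi_\nu=y^m+\sum_{j<m}c_{\nu,j}(x)y^j .
\]
Here $u_\nu>0$, $\Pi_\nu\ge0$ for all real $y$, and $u_\nu$, $1/u_\nu$, $c_{\nu,j}$ are bounded in $C^\infty$. Also $c_{\nu,j}(x)\to0$ as $x\to0$ and $\nu\to\infty$. For each $k$ there is $k'$ such that convergence in $C^{k'}$ gives the same conclusion with bounds in $C^k$.
\end{lemma}

\begin{proof}
The division theorem \cite{Mat}, \cite[Section 7.5]{Hor} gives, for compactly supported $f$ and small $c\in\R^m$,
\[
f=Q(x,y,c)\Big(y^m+\sum c_jy^j\Big)+\sum_{j<m}r_j(x,c)y^j .
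\]
The functions $Q,r_j$ depend linearly on $f$, and each of their $C^k$ norms is bounded by some $C^{k'}$ norm of $f$. For $f_\infty$ at the origin we have $r=0$, $Q>0$, and $\partial r/\partial c$ is invertible. Solve $r(x,c)=0$ by the implicit function theorem. The roots of $\Pi_\nu$ are small, so $\Pi_\nu\ge0$ for all real $y$.
\end{proof}

Part (1) of the next lemma is a weak form of Bony's theorem \cite{Bon}. Part (2) imitates the classical removal of complex roots from a sum of squares of polynomials.

\begin{lemma}\label{one}
Let $J'$ be a compact interval inside an open interval $J$.
\begin{enumerate}
\item For each integer $k$ there is $k'$ such that bounded families of nonnegative functions in $C^{k'}(J)$ are uniformly SOS in $\C^k$ on $J'$.
\item There is $k_0\ge3$ with the following property. If $R=A(x)y^2+2B(x)y+E(x)\ge0$ on $J\times\R$, then $R=\sum_{i\le N}(p_i(x)y+q_i(x))^2$ on $J'\times\R$. Here $N$ and the $\C^{5/2}$ norms of $p_i,q_i$ are bounded in terms of the $C^{k_0}$ norms of $A,B,E$.
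\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{loc} with $\sigma=2k$, it suffices to treat a sequence whose limit vanishes to order less than $2k$. Lemma \ref{prep} gives $f=u\,|\prod(x-z_j)|^2$ near $0$, a sum of two squares.

(2) Apply Lemma \ref{loc} with $\sigma=5$ to the matrix of $R$. Since $B^2\le AE$, one diagonal entry of the limit matrix, say $A$, vanishes to order at most four. Thus $A=u\pi$, where $\pi$ is a product of at most two factors $|x-z|^2$ with $z$ small. By (1), $AE-B^2=|d|^2$ for a vector function $d$ with as many bounded derivatives as we wish. Then $V=u^{-1/2}(Ay+B,d)$ satisfies
\begin{equation}\label{V}
V=\pi V_1(x)y+V_0(x),\qquad|V|^2=\pi R .
\end{equation}
It suffices to remove one factor from $\pi$ in \eqref{V}, passing from bounds in $C^m$ to bounds in $C^{m/2-1}$ for large even $m$.

After a translation, $z=i\ep$ with $\ep\ge0$. Let $T$ be the Taylor polynomial of $V_0$ at $0$ of degree $m-1$, and put $v=T(i\ep)$. Since $|V_0|^2=\pi E$ and $\pi(i\ep)=0$, the bilinear square satisfies $|v\cdot v|\le C\ep^m$. Up to a unimodular factor, $v=pe'+iqe''$ with $e',e''$ real orthonormal and $p\ge q\ge0$.

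Let $U$ be a real-linear isometry into a complex Euclidean space such that $Ue''=iUe'$, and extend it complex-linearly. Then $|Uv|=p-q\le|v\cdot v|^{1/2}\le C\ep^{m/2}$. Each term in
\[
\frac{UV_0}{x-i\ep}=\frac{U(V_0-T)}{x-i\ep}+\frac{U(T-v)}{x-i\ep}+\frac{Uv}{x-i\ep}
\]
is therefore bounded in $C^{m/2-1}$. So $UV/(x-i\ep)$, viewed as a real vector, satisfies \eqref{V} with $\pi$ replaced by $\pi/|x-i\ep|^2$.
\end{proof}

\subsection{Derivative estimates}

The following improves the exponent $(s')^j$ of \cite[Theorem 3.7]{KoSa} to $s'$.

\begin{lemma}\label{mono}
If $f$ is flat, smooth and $\omega_s$-monotone, then $|\nabla^jf|\le C_{j,s'}f^{s'}$ on $B(0,1)$ for all $j$ and all $0<s'<s$.
\end{lemma}

\begin{proof}
Let $K>j$ and $0<r\le|x|/2$. On the ball of radius $r$ inside $B_x$ and tangent to it at $x$, the Taylor polynomial of $f$ at $x$ of degree $K-1$ is $O(f(x)^s+r^K)$. Equivalence of norms on polynomials gives $|\nabla^jf(x)|\le Cr^{-j}(f(x)^s+r^K)$. Flatness allows $r=cf(x)^{s/K}$; if $f(x)=0$, let $r\to0$. Now take $K$ large.
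\end{proof}

\section{A higher dimensional SOS decomposition}

We run the Fefferman--Phong induction. The new point is that \eqref{G} passes without loss to the minimum of $f$ in one variable.

\begin{proof}[Proof of Theorem \ref{high}]
Assume \eqref{even}. Then
\[
f(x+h)\le f(x+h)+f(x-h)\le2f(x)+|\partial_h^2f(x)|+C\sum_{j}f(x)^{1-j/\sigma}|h|^j+C|h|^\sigma,
\]
with $j$ as in \eqref{even}. Young's inequality gives \eqref{G}.

We prove the following local statement by induction on $n$, the case $n=0$ being trivial. A bounded family of nonnegative functions in $\C^\sigma(B)$ that satisfy \eqref{G} for $x,x+h\in B$, with a common $A$, is uniformly SOS in $\C^{\sigma/2}$ on $B'$. The theorem then follows by a partition of unity at unit scale.

Condition \eqref{G} is invariant under the rescaling of Lemma \ref{loc}. So consider a sequence of functions $f$ converging with all derivatives of order less than $\sigma$ to $f_\infty$, where one of these derivatives of $f_\infty$ is nonzero at $0$. If $f_\infty(0)>0$, we use $\sqrt f$. If $f_\infty(0)=0$, then $\nabla^2f_\infty(0)\ne0$, since otherwise \eqref{G} gives $0\le f_\infty(h)\le A|h|^\sigma$. After a rotation, $\partial_n^2f_\infty(0)>0$.

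For $x'$ in a fixed small ball, $f(x',\cdot)$ has a unique minimum point $X(x')$ in a fixed interval, and $X$ is bounded in $\C^{\sigma-1}$. Put $F(x')=f(x',X(x'))$. Then
\[
f=F+H\,(x_n-X)^2,\qquad H=\int_0^1(1-\tau)\,\partial_n^2f(x',X+\tau(x_n-X))\,d\tau\ge c .
\]
The function $\sqrt H\,(x_n-X)$ is bounded in $\C^{\sigma-2}\subset\C^{\sigma/2}$. Since $\nabla F=(\nabla_{x'}f)(x',X)$, the function $F$ is bounded in $\C^\sigma$.

Put $x=(x',X(x'))$ and $h=(h',\nabla X(x')\cdot h')$. Because $\partial_nf(x)=0$, we have $\partial_{h'}^2F(x')=\partial_h^2f(x)$. By minimality, for small $x',h'$,
\[
F(x'+h')\le f(x+h)\le A\left(F(x')+|\partial_{h'}^2F(x')|+C|h'|^\sigma\right).
\]
So the inductive hypothesis applies to $F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $\gamma>2$. With $\sigma=2\gamma$ we have $1-4/\sigma<s$, so Lemma \ref{mono} gives \eqref{even} on the unit ball. The local statement just proved applies near $0$, and $\sqrt f$ is smooth elsewhere. The negative assertion is Theorem \ref{counter}(3).
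\end{proof}

\section{A two dimensional SOS decomposition}

Throughout this section $k=k_0$ is the integer of Lemma \ref{one}, $I=[-1,1]$, and $\Pol_m$ is the space of polynomials in $x$ of degree at most $m$. When arguing with sequences we omit the index and pass to subsequences freely.

\subsection{Quartics and selections}

By a \emph{quartic} on an interval $J$ we mean a function
\[
P(x,y)=(y^2+a(x))^2+b(x)y+e(x),\qquad a,b,e\in C^\infty(J),
\]
that is \emph{nonnegative} on $J\times\R$. Convergence and nearness refer to $(a,b,e)$ in $C^\infty$. For real $t$,
\begin{equation}\label{ferrari}
P=(y^2+a-t)^2+R_t,\qquad R_t=2ty^2+by+e+2at-t^2 .
\end{equation}
The discriminant of $R_t$ in $y$ is $8D$, where
\[
D(x,t)=t^3-2at^2-et+\tfrac18b^2 .
\]

\begin{lemma}\label{roots}
For each $x$ the roots of $D$ are real and satisfy $t_0\le0\le t_-\le t_+$. We have $R_t\ge0$ for all $y$ if and only if $t_-\le t\le t_+$. If $P(x,\cdot)>0$, then $t_-<t_+$.
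\end{lemma}

\begin{proof}
Write $P=((y-u)^2+v_1^2)((y+u)^2+v_2^2)$ with $v_i\ge0$. Comparing coefficients gives $t_0=-2u^2$ and $t_\pm=\frac12(v_1\pm v_2)^2$. Moreover $R_{t_\pm}$ is the square of the imaginary part of $(y-u+iv_1)(y+u\pm iv_2)$. Since $R_t$ is concave in $t$, the set where $R_t\ge0$ is an interval containing $t_\pm$. On this interval $t\ge0$ and $D\le0$, so it is no larger than $[t_-,t_+]$.
\end{proof}

A \emph{selection} of $P$ is a function $t(x)$ with $t_-\le t\le t_+$. It suffices that $t>0$ and $D(x,t)\le0$. Selections can be glued by partitions of unity. One selection is the larger critical point of $D$,
\begin{equation}\label{crit}
t^*=\tfrac13\left(2a+\sqrt{4a^2+3e}\right).
\end{equation}
The radicand vanishes only if all three roots coincide, that is, only if $a=b=e=0$. The rescaling
\begin{equation}\label{scale}
P\longmapsto s^{-4K}P(x_0+sx,s^Ky)
\end{equation}
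divides $a,b,e$ and selections by $s^{2K},s^{3K},s^{4K}$ and $s^{2K}$ respectively.

\begin{lemma}\label{alt}
Let $P$ be a quartic on $I$ and let $\mathcal T=t_1+w\Pol_m$, with $t_1$ a polynomial. Assume either that $w=1$, or that $w=1-x^2$ and $t_-<t_1<t_+$ at $x=\pm1$. Suppose that $P+\eta_0$ has a selection in $\mathcal T$ for some $\eta_0>0$, while $P$ has none. Then there are $\eta\in(0,\eta_0]$, a selection $t\in\mathcal T$ of $P+\eta$, and $m+2$ points of $I$ at which $t$ equals alternately the roots $t_+$ and $t_-$ of $P+\eta$.
\end{lemma}

\begin{proof}
By compactness there is a least $\eta>0$ for which a selection $t\in\mathcal T$ exists. The sets $\{t=t_\pm\}$ are compact and disjoint, and $w>0$ on them. If there were no $m+2$ alternating points, some $p\in\Pol_m$ would be positive on $\{t=t_-\}$ and negative on $\{t=t_+\}$. Then $t_-<t+cwp<t_+$ on $I$ for small $c>0$. By continuity of the roots, $\eta$ could be decreased.
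\end{proof}

We call these points \emph{upper} and \emph{lower contacts}. With $D$ formed from $P+\eta$, put
\[
\Phi(x)=D(x,t(x))\le0,\qquad\Psi(x)=(\partial_tD)(x,t(x)).
\]
Every contact is a zero of $\Phi$, and a multiple zero unless it is $\pm1$. At upper contacts $\Psi>0$, and at lower contacts $\Psi\le0$.

Below, normalized versions of $\Phi$ and $\Psi$ converge in $C^\infty$ to polynomials, and we use two consequences of Rolle's theorem. If the limit of $\Phi$ is nonzero, its order at a point is at least the total multiplicity of the zeros tending to that point. If $\Psi$ is alternately $>0$ and $\le0$ at $p+1$ points, its limit either vanishes identically or has degree at least $p$. For the second fact, subtract a small positive constant from $\Psi$.

\subsection{Selections near model quartics}

We use the following case of \cite[Theorem 3(B)]{FIL}. There are $k^\#$ and $C^\#$, depending only on $k$, with this property. Let a closed interval $K(x)\subset\R$ be given for each $x\in\R$. Suppose that for each set $S$ of at most $k^\#$ points, some function of $C^{k,1}(\R)$ norm at most $1$ lies in $K(x)$ for $x\in S$. Then some function of norm at most $C^\#$ lies in $K(x)$ for all $x$.

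\begin{lemma}\label{semi}
\begin{enumerate}
\item Let $a_0=cx$ with $c\ne0$, or $a_0=-cx^2$ with $c>0$. There are a neighbourhood $U$ of $(a_0,0,0)$ in $C^\infty(I)^3$ and constants $\mu_0,C>0$ with the following property. A quartic with $(a,b/\mu,e/\mu)\in U$ for some $0<\mu\le\mu_0$ has a selection on $[-\frac12,\frac12]$ of $C^k$ norm at most $C\mu$.
\item Let $P_0$ be a quartic with cubic $(t-\kappa x^2)^2(t-\kappa_0x^2)$, where $\kappa>0\ge\kappa_0$. All quartics on $I$ near $P_0$ have selections on $[-\frac12,\frac12]$ with uniformly bounded $C^k$ norms.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=2k^\#+2$. For a set $S\subset[-\frac12,\frac12]$ of $k^\#$ points, let $W=\prod_{\xi\in S}(x-\xi)^2$. Adding a multiple of $W$ to $P$ does not change $t_\pm$ on $S$. By the finiteness principle it suffices to prove the following, uniformly in $S$. In case (1), $P+\mu W$ has a selection on $I$ in $\Pol_d$ of size $O(\mu)$. In case (2), $P+\mu^2W$ has a selection on $I$ in $\Pol_d$ for some $\mu\le1$; its size is then automatically bounded.

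\textbf{Case} (1). Let $t\in\Pol_d$ be a selection of $P+\mu(W+\eta)$ with $\eta$ bounded. On a subinterval where $a$ is negative and bounded away from $0$, the inequality $R_t\ge0$ at $y=0$ gives $0\le t\le C\mu$. So $t=\mu\tau$ with $\tau$ bounded in $\Pol_d$, and only existence is in question. Suppose it fails along a sequence with $\mu\to0$ and $(a,b/\mu,e/\mu)\to(a_0,0,0)$. For $P+\mu(W+\eta)$ we have
\[
\mu^{-2}D(x,\mu\tau)=-2a_0\tau^2-(W+\eta)\tau+o(1).
\]
So $\tau=1$ gives a selection when $\eta$ is a large constant.

\textbf{Case} (2). Suppose existence fails along a sequence $P\to P_0$. Let $\mu\to0$ so slowly that $\mu^{-3}(P-P_0)\to0$. For $P+\mu^2(W+\eta)$ and bounded $t=\kappa x^2+\mu\tau$,
\[
\mu^{-2}D=\tau^2\big((\kappa-\kappa_0)x^2+\mu\tau\big)-(W+\eta)(\kappa x^2+\mu\tau)+o(\mu).
\]
Again $\tau=1$ gives a selection when $\eta$ is a large constant. For any selection in $\Pol_d$ we have $\mu\tau\to0$ on $[\frac12,1]$, and then $D\le0$ shows that $\tau$ is bounded.

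\textbf{The count}. In both cases Lemma \ref{alt} gives $d+2$ alternating contacts. Pass to limits $\tau\in\Pol_d$ and $V=\lim(W+\eta)$. Then $\mu^{-2}\Phi$ and $\mu^{-1}\Psi$ tend to
\[
\Phi_\infty=\alpha\tau^2+\beta\tau+\gamma,\qquad\Psi_\infty=2\alpha\tau+\beta,
\]
where $(\alpha,\beta,\gamma)$ is $(-2a_0,-V,0)$ or $((\kappa-\kappa_0)x^2,0,-\kappa x^2V)$. Thus $\beta,\gamma\in\Pol_d$. The polynomial $\Delta=\beta^2-4\alpha\gamma\in\Pol_{2d}$ is nonnegative on $\R$ and positive at $\pm1$, and
\[
\Psi_\infty^2=\Delta+4\alpha\Phi_\infty .
\]
If $\Phi_\infty\equiv0$, then $\Psi_\infty$ is nonzero of degree at most $d$, which is incompatible with $d+2$ contacts.

So $\Phi_\infty\not\equiv0$, and it has at least $2d+2$ zeros in $I$. This forces $\deg\tau=d$, $\deg\Phi_\infty=2d+2$, and $\alpha$ to be a positive multiple of $x^2$. It also forces the extreme contacts to be $\pm1$, and $\Phi_\infty>0$ outside $I$. Hence $\Psi_\infty$ has no zero in $|x|\ge1$. Its degree $d+2$ is even, so $\Psi_\infty(1)\Psi_\infty(-1)>0$. But the number of contacts is even, so the extreme ones have opposite types. This is a contradiction.
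\end{proof}

\begin{lemma}\label{half}
Let $P_0=(y^2+c_1x)^2+c_2x^2$ with $c_2>0$. All quartics on $I$ near $P_0$ have selections in a bounded subset of $\Pol_2$.
\end{lemma}

\begin{proof}
For small $\kappa>0$ we have $D_0(x,\kappa x^2)=\kappa x^4(\kappa^2x^2-2c_1\kappa x-c_2)<0$ on $I\setminus\{0\}$. If the coefficients of $P$ are within $\delta$ of those of $P_0$, then \eqref{ferrari} shows that $\kappa x^2+\delta$ is a selection of $P+C\delta$.

Suppose that along a sequence $P\to P_0$ there is no selection in $\kappa x^2+\Pol_1$. Lemma \ref{alt} gives selections with three contacts and $\eta\to0$. Their limit is a selection of $P_0$, so it is nonnegative and vanishes at $0$. It is therefore $\kappa x^2$. All three contacts tend to $0$, where $D_0(x,\kappa x^2)$ must then vanish to order six. Its order is four.
\end{proof}

\begin{lemma}\label{def}
Consider a sequence of quartics on $I$ with coefficients $(a,\mu b,\mu e)$, where $0<\mu\le1$. Assume the following.
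\begin{enumerate}
\item[(i)] $\mu\to\mu_*$ and $(a,b,e)\to(a_*x^2,b_*x^3,e_*x^4)$, and the polynomial $F(\theta)=\mu_*\theta^3-2a_*\theta^2-e_*\theta+\frac18b_*^2$ is negative at some $\kappa>0$.
\item[(ii)] For some positive $\ep\to0$, the triple $(\ep^{-2}a,\ep^{-3}b,\ep^{-4}e)(\ep x)$ converges on compact sets to $(\bar a,\bar b,\bar e)$, with $(\bar b,\bar e)\not\equiv0$.
\item[(iii)] If $\mu_*=0$, then $\bar a(0)<0<a_*$.
\end{enumerate}
Then eventually there are selections $\mu\tau$ with $\tau$ in a bounded subset of $\Pol_5$.
\end{lemma}

\begin{proof}
The limits $\bar a,\bar b,\bar e$ equal $a_*x^2,b_*x^3,e_*x^4$ plus polynomials of lower degree. For $P+\mu\eta$ we use the normalized cubic
\[
\mu^{-2}D(x,\mu\tau)=\mu\tau^3-2a\tau^2-(e+\eta)\tau+\tfrac18b^2,
\]
and we form $\Phi,\Psi$ from it. We seek $\tau$ in $\mathcal T=\kappa x^2+(1-x^2)\Pol_3$.

\textbf{Step 1: existence for $\eta=C\ep^4$, and bounds}. By Taylor's formula, on $L\ep\le|x|\le1$ the ratios $a/x^2,b/x^3,e/x^4$ are within $O(1/L)+o(1)$ of $a_*,b_*,e_*$. For large $L$ the cubic is therefore negative there, both at $\kappa x^2$ and at $\kappa x^2+\ep^2(1-x^2)$. On $|x|\le L\ep$ its value at the latter function is at most $C\ep^6-\eta\ep^2/2$. So this function gives a selection when $\eta$ is a large multiple of $\ep^4$.

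Any $\tau\in\mathcal T$ that gives a selection with $\eta=O(\ep^4)$ is $O(\ep^2)$ on $|x|\le c\ep$. If $\mu_*>0$, this follows from the size of $t_+$. If $\mu_*=0$, it follows from (iii) and $R_t\ge0$ at $y=0$. Hence $\tau^{(j)}(0)=O(\ep^{2-j})$ for $j\le2$. If $\tau$ were unbounded, then $\tau/\|\tau\|$ would tend to a nonzero multiple of $(1-x^2)x^3$, although $\tau\ge0$. So $\tau$ is bounded.

\textbf{Step 2: the count at unit scale}. Suppose that $\eta=0$ is not attained. Lemma \ref{alt} gives five alternating contacts inside $(-1,1)$. In the limit,
\[
\tau\to x^2\theta(x),\qquad\theta=\kappa+(1-x^2)(\beta_0+\beta_1x),\qquad\Phi\to x^6F(\theta(x)).
\]
The set $\{\theta>0:F(\theta)<0\}$ is an interval $(\kappa_-,\kappa_+)$, with $\kappa_+=\infty$ if $\mu_*=0$. The function $\theta$ takes its values in the closure of this interval. The finite endpoints are simple roots of $F$ unless $\kappa_-=b_*=e_*=0$. These facts follow from Lemma \ref{roots} if $\mu_*>0$, and from the concavity of $F$ if $\mu_*=0$.

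Away from $0$, the function $\kappa x^2$ separates the two roots. So an upper contact with limit $x_*\neq0$ has $\theta(x_*)=\kappa_+$, and a lower one has $\theta(x_*)=\kappa_-$. Thus $x_*$ is an interior maximum or minimum of the nonconstant function $\theta$, and only one of the five contacts tends to it.

If $\beta_1\ne0$, then $\theta$ has one local maximum and one local minimum, on opposite sides of $0$. Also $F(\theta(0))\ne0$ because $\theta'(0)\ne0$, so at most three contacts tend to $0$. The first and fifth contacts then have opposite types, which is absurd.

Hence $\beta_1=0$ and all five contacts tend to $0$. So $F(\theta(0)-\beta_0x^2)=O(x^4)$, and $\theta(0)$ is a multiple root of $F$. We conclude that $\theta(0)=b_*=e_*=0$, and then $a_*>0$.

\textbf{Step 3: the count at scale $\ep$}. Now $\ep^{-2}\tau(\ep x)\to\bar\tau\in\Pol_1$ and $\ep^{-4}\eta\to\bar\eta\ge0$. Consequently
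\[
\ep^{-4}\Psi(\ep x)\to\bar\Psi=3\mu_*\bar\tau^2-4\bar a\bar\tau-\bar e-\bar\eta\in\Pol_3 .
\]
We have the identity
\begin{equation}\label{id}
\tau\Psi=\Phi-\tfrac18b^2-2\tau^2(a-\mu\tau).
\end{equation}
Also $\Psi=-(e+\eta)\le0$ where $\tau=0$. So $\Psi\le0$ wherever $\mu\tau\le a$. For large $L$ this includes the set $L\ep\le|x|\le1/L$, and so the upper contacts lie in $|x|<L\ep$. Two upper contacts, the lower contact between them, and $\pm L\ep$ are five points at which $\Psi$ alternates. Therefore $\bar\Psi\equiv0$.

The limit of \eqref{id} now gives $\frac18\bar b^2+2\bar\tau^2(\bar a-\mu_*\bar\tau)\le0$. Taking $|x|$ large shows that $\bar b\equiv\bar\tau\equiv0$, and then $\bar e\equiv-\bar\eta$.

Finally, a quartic has $e\ge0$ wherever $a\le0$, as we see from $y=\pm\sqrt{-a}$. If $\mu_*=0$, this and (iii) give $\bar e(0)\ge0$. If $\mu_*>0$, then $\bar a\le\mu_*\bar\tau=0$ at the limit of a rescaled upper contact. There the limit quartic $(y^2+\bar a)^2+\mu_*\bar e$ gives $\bar e\ge0$. In both cases $\bar e\equiv0$, contrary to (ii).
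\end{proof}

\subsection{A provisional selection theorem}

The model $(y^2+x^2)^2$ calls for a weaker conclusion than a bounded smooth selection. It is also the source of the counterexample in Theorem \ref{counter}(1).

\begin{definition}
A quartic is \emph{$M$-controlled} on $J$ if there are a selection $t$ and a $1$-Lipschitz function $\ell:J\to[0,M]$, with at most one zero, such that off this zero $t$ is $C^k$ and, for $0\le j\le k$,
\begin{equation}\label{control}
|a^{(j)}|\le M\ell^{2-j},\quad|t^{(j)}|\le M\ell^{3-j},\quad|b^{(j)}|\le M\ell^{4-j},\quad|e^{(j)}|\le M\ell^{5-j}.
\end{equation}
\end{definition}

\begin{theorem}\label{prov}
Let $P_\infty$ be a quartic near $0$ for which at least one of the relations $a=O(x^3)$, $b=O(x^5)$, $e=O(x^6)$ fails. Then for some $M$, all quartics near $P_\infty$ are $M$-controlled on $[-1/M,1/M]$.
\end{theorem}

\begin{proof}
A selection that is bounded in $C^k$ suffices, with $\ell\equiv1$. Let
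\[
K=\min\left(\tfrac12\operatorname{ord}a,\ \tfrac13\operatorname{ord}b,\ \tfrac14\operatorname{ord}e\right)<\tfrac32,
\]
where the orders are those of $P_\infty$ at $0$. If $K=0$, use \eqref{crit}.

If $K>0$, the rescalings \eqref{scale} of $P_\infty$ at $x_0=0$ converge as $s\to0$ to a quasihomogeneous quartic $P_0\ne y^4$. A fixed rescaling only changes $M$, so it suffices to treat quartics near $P_0$ on $[-2,2]$. If $2K$ were not an integer, $P_0$ would be $y^4+cx^{3K}y$, or $y^4+cx^{4K}$ with $4K$ odd. Neither is nonnegative. So $K=\frac12$ or $K=1$.

If $K=\frac12$, then $P_0=(y^2+c_1x)^2+c_2x^2$ with $c_2\ge0$. Lemma \ref{half} applies if $c_2>0$, and Lemma \ref{semi}(1) applies if $c_2=0$.

If $K=1$, then $P_0$ has coefficients $(a_*x^2,b_*x^3,e_*x^4)$, and its cubic has roots $\kappa_0x^2,\kappa_-x^2,\kappa_+x^2$, not all zero. If $\kappa_-=\kappa_+$, Lemma \ref{semi} applies: part (1) if $\kappa_\pm=0$, and part (2) otherwise. If $\kappa_-<\kappa_+$ and $(b_*,e_*)\ne0$, Lemma \ref{def} applies to every sequence $P\to P_0$, with $\mu=1$ and $\ep\to0$ slowly.

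There remains $P_0=(y^2+a_*x^2)^2$ with $a_*>0$. Suppose that $P=P_\nu\to P_0$ and that $P_\nu$ is not $\nu$-controlled on $[-1/\nu,1/\nu]$. We will control a subsequence on a fixed interval with constants $o(\nu)$, which is a contradiction. After translations by $o(1)$ we have $a'(0)=0$. Put
\[
\ep=\max\Big\{|a(0)|^{1/2},\ \max_{j\le2}|b^{(j)}(0)|^{1/(3-j)},\ \max_{j\le3}|e^{(j)}(0)|^{1/(4-j)}\Big\}\to0 .
\]
Let $\lambda$ be the least number such that, with $0^0=1$,
\[
|b^{(j)}(0)|\le\lambda\ep^{3-j}\ \ (j\le3),\qquad|e^{(j)}(0)|\le\lambda\ep^{4-j}\ \ (j\le4).
\]
Eventually $\lambda\le1$. If $\lambda$ is bounded away from $0$, then $\ep>0$ and Lemma \ref{def} applies with $\mu=1$.

So assume $\lambda\to0$, which implies $|a(0)|=\ep^2$. Put $\ell=(\max(\lambda,\ep)^2+x^2)^{1/2}$. Taylor's formula gives the bounds \eqref{control} for $a,b,e$, and also
\[
|b|\le C\ell(\ep+|x|)^3,\qquad|e|\le C\ell(\ep+|x|)^4 .
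\]
Let $t^{\rm out}=L\ell a$, with $L$ a large constant. It obeys \eqref{control}. Where $a\ge c(\ep+|x|)^2$ and $L\ell\le1$, we have
\[
D(x,t^{\rm out})\le(-L^2+CL+C)\,\ell^2a^3\le0,
\]
so $t^{\rm out}$ is a selection there. If $a(0)\ge0$, this covers a fixed interval about $0$ and we are done. Otherwise $a(0)=-\ep^2<0$, and $t^{\rm out}$ is a selection on $C_1\ep\le|x|\le c$. We fill the gap in two cases.

\textbf{Case I}: $\lambda=O(\ep)$. Rescale by \eqref{scale} with $K=1$ and $s=\ep$. The new coefficients satisfy $a\to a_*x^2-1$ and $b,e=O(\ep)$ in $C^\infty([-3C_1,3C_1])$. We find selections that are $O(\ep)$ in $C^k$ on three kinds of sets.

Near each of the two zeros of $a_*x^2-1$, rescale with $K=\frac12$ and a small fixed $s$, and apply Lemma \ref{semi}(1) with $\mu$ a large multiple of $\ep$. Where $a\le-c$, use $t^*=e/(\sqrt{4a^2+3e}-2a)$. Where $a\ge c$, use a large multiple of $\ep$.

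Gluing these and undoing the rescaling gives a selection on $|x|\le2C_1\ep$ whose $j$th derivative is $O(\ep^{3-j})$. There $\ell\approx\ep$, so it can be glued to $t^{\rm out}$ with bounded constants.

\textbf{Case II}: $\ep/\lambda\to0$. Let $s\to0$ so slowly that $\ep/(s\lambda)\to0$ and $s^{-k}=o(\nu)$, and put $r=s\lambda$. The quartic $r^{-4}P(rx,ry)$ has coefficients $(\tilde a,\lambda\tilde b,\lambda\tilde e)$, where
\[
\tilde a=\frac{a(rx)}{r^2},\qquad\tilde b=\frac{b(rx)}{\lambda r^3},\qquad\tilde e=\frac{e(rx)}{\lambda r^4}.
\]
We have $|\tilde b^{(j)}(0)|\le(\ep/r)^{3-j}$ for $j\le3$, and the higher derivatives of $\tilde b$ are $O(s)$. The same holds for $\tilde e$ with $4$ in place of $3$. So a subsequence satisfies the hypotheses of Lemma \ref{def}, with $\mu=\lambda$ and with $\ep/r$ in place of $\ep$. Indeed $\bar a=a_*x^2-1$, the definition of $\lambda$ gives $(\bar b,\bar e)\not\equiv0$, and $F(\kappa)<0$ for large $\kappa$.

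We obtain a selection $\lambda r^2\tau(x/r)$ of $P$ on $|x|\le r$, where $\ell\approx\lambda$. Gluing it to $t^{\rm out}$ on $r/2\le|x|\le r$ gives \eqref{control} with constant $Cs^{-k}=o(\nu)$.
\end{proof}

\subsection{From selections to squares}

\begin{lemma}\label{pass}
Let $0<r\le M$, and let $P$ be $M$-controlled on $[-2r,2r]$ with $\ell\le Mr$. Then on $[-r,r]\times\R$,
\[
P=(y^2+a+u)^2+\sum_{i\le N}v_i^2,
\]
where $N$ depends only on $M$, and each of the functions $w=u,v_i$ satisfies
\begin{equation}\label{small}
|\nabla^jw|\le Nr^{5/2-j}\ \ (j\le2),\qquad[\nabla^2w]_{1/2}\le N .
\end{equation}
\end{lemma}

\begin{proof}
Write $P=q^2+R$ as in \eqref{ferrari}, with $q=y^2+a-t$. At a zero of $\ell$ we have $P=y^4$ and $R=0$. Take a partition \eqref{pu} for $\ell$, with functions $\phi_m(x)$, centres $x_m$, and $\ell_m=\ell(x_m)$. Let $0\le\chi\le1$ be a smooth cutoff equal to $1$ on $I$, and put $\chi_m=\chi(y/L\ell_m)$ with $L$ large.

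By \eqref{control}, the nonnegative quadratic $\ell_m^{-5}R(x_m+\ell_mx,\ell_my)$ has coefficients bounded in $C^k$ on a fixed interval. By Lemma \ref{one}(2), $\phi_m^2\chi_m^2R$ is a sum of boundedly many squares of functions obeying \eqref{small} with $\ell_m$ in place of $r$. Regrouping gives the $v_i$.

The remainder $R_1=\sum\phi_m^2(1-\chi_m^2)R$ is nonnegative. On its support $|y|\ge cL\ell$, so $q\ge y^2/2$ there if $L$ is large. On that set, for $j\le3$,
\[
|\nabla^jq|\le Cy^2\ell^{-j},\qquad|\nabla^jR_1|\le Cy^2\ell^{3-j}.
\]
Put $u=-t+R_1/(q+\sqrt{q^2+R_1})$, the fraction being $0$ off the support of $R_1$. Then $(y^2+a+u)^2=q^2+R_1$, and $|\nabla^ju|\le C\ell^{3-j}$ for $j\le3$. So $u\in C^{2,1}$, and \eqref{small} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
\textbf{Step 1: quartics}. We show that a bounded family of quartics on an interval is uniformly SOS in $\C^{5/2}$ on $J'\times I$, for any smaller interval $J'$.

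Define $\varrho$ by \eqref{rho} from $a,b,e$, with exponents $3,\frac92,6$. Where $\varrho(x_0)>0$, apply \eqref{scale} with $K=\frac32$ and $s=\varrho(x_0)$. The resulting quartics form a bounded family, and every element of its closure satisfies the hypothesis of Theorem \ref{prov}. By compactness they are all $M$-controlled on $[-1/M,1/M]$, with a single $M$.

Undo the scaling, and multiply $\ell$ by $\varrho(x_0)$. Since $3\ge2$, $\frac92\ge4$ and $6\ge5$, and since $t$ has weight exactly $3$, the bounds \eqref{control} persist. Thus $P$ is uniformly controlled on $|x-x_0|\le\varrho(x_0)/M$, with $\ell\le M\varrho(x_0)$.

Take a partition \eqref{pu} for $\varrho$. Lemma \ref{pass} gives $P=(q_0+u_\nu)^2+\sum_iv_{\nu,i}^2$ over the support of $\phi_\nu$, where $q_0=y^2+a$ does not depend on $\nu$. By Lagrange's identity,
\[
P=\Big(q_0+\sum_\nu\phi_\nu^2u_\nu\Big)^2+\sum_{\nu<\nu'}\big(\phi_\nu\phi_{\nu'}(u_\nu-u_{\nu'})\big)^2+\sum_{\nu,i}(\phi_\nu v_{\nu,i})^2 .
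\]
This also holds where $\varrho=0$, since there $P=q_0^2$. By \eqref{small}, each localized term is bounded in $\C^{5/2}$. Regrouping completes Step 1.

\textbf{Step 2: smooth functions}. Consider a family of nonnegative functions that is bounded in $C^\infty$ on a disc. By Lemma \ref{loc} with $\sigma=5$, it suffices to treat a sequence converging to a function whose order at $0$ is $m\in\{0,2,4\}$. After a rotation, Lemma \ref{prep} gives $f=u\Pi$, with $\Pi$ nonnegative and monic of degree $m$ in $y$.

If $m=0$, use $\sqrt u$. If $m=2$, complete the square in $y$ and apply Lemma \ref{one}(1) to the remainder. If $m=4$, a smooth substitution $y\mapsto y-c_3(x)/4$ turns $\Pi$ into a quartic, and Step 1 applies. By a partition of unity at unit scale, every family of nonnegative functions with uniformly bounded derivatives of each order on $\R^2$ is uniformly SOS in $\C^{5/2}(\R^2)$.

\textbf{Step 3: finitely many derivatives}. Suppose that for each $N$ some $f_N$ violates the first assertion of the theorem. By mollification and the Arzel\`a--Ascoli theorem, we may assume that all derivatives of $f_N$ are bounded. Since $\|f_N\|_{C^N}\le1$, the family $\{f_N\}$ then has uniformly bounded derivatives of each order. This contradicts Step 2. The second assertion follows by a partition of unity, because $N$ is absolute.
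\end{proof}

\section{Counterexamples}

As in \cite{BBCP,KoSa}, we place small copies of model functions near the origin and argue by compactness. Put
\[
x_k=(2^{-k},0,\dots,0),\qquad r_k=4^{-k},\qquad\mu_k=e^{-2^k},\qquad\varphi(x)=e^{-1/|x|}.
\]
Let $0\le\chi\le1$ be smooth, supported in $B(0,\frac14)$ and equal to $1$ on $B(0,\frac18)$. Set $\chi_k=\chi((\cdot-x_k)/r_k)$. These functions have disjoint supports, on which $\varphi\approx\mu_k$. Given $F_k\ge0$ on $B(0,\frac14)$, define
\begin{equation}\label{f}
f=\Big(1-\sum_{k\ge1}\chi_k\Big)\varphi+\sum_{k\ge1}\mu_k\chi_k\,F_k\Big(\frac{\cdot-x_k}{r_k}\Big).
\end{equation}
If the $F_k$ are bounded in $\C^\sigma$, then $f\in\C^\sigma$. If they are positive and bounded in $C^\infty$, then $f$ is elliptical, flat and smooth.

Suppose that $f=\sum_{i\le N}g_i^2$ near $0$, with $g_i\in\C^\gamma$. Then for large $k$ we have $F_k=\sum_ig_{i,k}^2$ on $B(0,\frac18)$, and the top order H\"older seminorm of $g_{i,k}$ is at most $C\mu_k^{-1/2}r_k^\gamma$. We now rule this out in each case.

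\subsection{Proof of part (1) of Theorem \ref{counter}}

In polar coordinates, with $\ep=\ep_k=\mu_k^k$, let
\[
F_k=(r^2-\ep^2)^2+\ep^5+r^5\cos5\theta+101\ep^6 .
\]
This is a polynomial, and it is positive for $r\le\ep$. For $r\ge\ep$ put $u=r^2-\ep^2$. Then $r^5-\ep^5\le\frac52r^3u$, so
\[
F_k\ge u\left(u-\tfrac52r^3\right)+101\ep^6 .
\]
The first term is at least $-100\ep^6$ if $r\le2\ep$, and it is nonnegative if $2\ep\le r\le\frac14$. Thus $F_k>0$.

Let $\gamma=2+\beta$ with $\frac12<\beta\le1$. On the circle $r=\ep$, the functions $\ep^{-5/2}g_{i,k}$ are bounded. They differ from their quadratic Taylor polynomials by $O(\mu_k^{-1/2}\ep^{\beta-1/2})=o(1)$. The sum of their squares is $1+\cos5\theta+o(1)$. So $1+\cos5\theta$ is a uniform limit of trigonometric polynomials of degree at most four, which is false.

\subsection{Proof of part (2) of Theorem \ref{counter}}

Let $m$ be smooth, with $m(X)\ge3|X|^{4/3}$ and equality for $|X|\ge1$. With $\ep=\mu_k^k$ and $\delta=\ep^{\sigma/4}\le\ep$, let
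\[
F_k(x,y)=y^4-4\delta^3\ep^{-1}xy+\delta^4m(x/\ep).
\]
These functions are bounded in $\C^\sigma$. They are nonnegative because $4XY\le Y^4+3|X|^{4/3}$.

Let $\gamma=2+\beta$ with $\frac\sigma4-1<\beta\le1$, and put $G_{i,k}(X,Y)=\delta^{-2}g_{i,k}(\ep X,\delta Y)$ on $[1,2]\times[0,2]$. These functions are bounded. Moreover $\partial_YG_{i,k}$ differs from an affine function by $O(\mu_k^{-1/2}\ep^{1+\beta}/\delta)=o(1)$. Passing to the limit, we obtain constants $c_i$, affine functions $p_i$, and numbers $q_i(X)$ such that
\[
\sum_i\big(c_iY^2+p_i(X)Y+q_i(X)\big)^2=Y^4-4XY+3X^{4/3},\qquad1\le X\le2 .
\]
Comparing coefficients gives $\sum c_i^2=1$, $\sum c_ip_i=0$ and $\sum p_i^2=-2\sum c_iq_i$.

At $Y=X^{1/3}$ the right side vanishes, and hence so does each bracket. Multiplying the brackets by $c_i$ and summing gives $\sum c_iq_i=-X^{2/3}$. Thus $\sum p_i(X)^2=2X^{2/3}$ on $[1,2]$, which is impossible for affine $p_i$.

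\subsection{Proof of part (3) of Theorem \ref{counter}}

By Hilbert \cite{Hil}, there is a nonnegative quartic form $L$ in $n+1\ge4$ variables that is not a sum of squares of quadratic forms. The cone of sums of squares is closed, so we may take $L$ positive definite. Define $\ep_k$ by $\omega(\mu_k\ep_k^4)=\mu_k$. Then $\ep_k\to0$. Let $F_k(x)=L(\ep_k,x)\ge c\ep_k^4$.

For $|y|\le|x|\le1$ we have $f(y)\le C\varphi(x)$. Off the supports of the $\chi_k$, we have $\varphi=f\le\omega(f)$. On the support of $\chi_k$, we have $f\ge c\mu_k\ep_k^4$, so concavity gives $\omega(f)\ge c\mu_k\ge c'\varphi$. Hence $f$ is $\omega$-monotone.

Suppose that $\omega\ge\omega_s$ near $0$, and let $\gamma=2/(1-s)$. For large $k$ we have $\mu_k\ge(\mu_k\ep_k^4)^s$, which is the same as $\mu_k^{1/2}\ep_k^2\ge\ep_k^\gamma$. On the unit ball the functions $\ep_k^{-2}g_{i,k}(\ep_k\xi)$ are bounded, and their squares add up to $L(1,\xi)$. They differ from polynomials of degree less than $\gamma$ by
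\[
O\big(\mu_k^{-1/2}r_k^\gamma\ep_k^{\gamma-2}\big)=O(r_k^\gamma)=o(1).
\]
In the limit, $L(1,\xi)$ is a sum of squares of polynomials, necessarily of degree at most two. Homogenizing contradicts the choice of $L$. The last assertion of part (3) follows on letting $s\to0$. This completes the proof of Theorem \ref{counter}.

\medskip

Together with the theorems of Bony and of Fefferman and Phong, these results give the full answer to Problem \ref{prob1}.

\begin{theorem}
Every smooth nonnegative function on $\R^n$ is locally a finite sum of squares of $\C^\gamma$ functions if and only if
\[
n=1,\qquad\text{or}\qquad n=2\ \text{ and }\ \gamma\le\tfrac52,\qquad\text{or}\qquad n\ge3\ \text{ and }\ \gamma\le2 .
\]
The answer is the same for elliptical flat smooth functions.
\end{theorem}

\begin{proof}
Sufficiency is Lemma \ref{one}(1), Theorem \ref{plane} and \cite{FePh}, respectively. Necessity follows from parts (1) and (3) of Theorem \ref{counter}.
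\end{proof}

\end{document}
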